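\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\D{{\mathbb D}}
\def\HH{{\mathbb H}}
\def\1{{\bf 1}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\U{{\mathcal U}}
\def\F{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cD{{\mathcal D}}
\def\cN{{\mathcal N}}
\def\Om{\Omega}
\def\Dom{{\rm Dom}\,}
\def\pf{\noindent{\bf Proof: \,}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\begin{center}
{\Large\bf A characterization of the vertex operator algebras\\[1mm]
$L(c,0)$ with $1<c<3/2$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A simple unitary vertex operator algebra of central charge $1<c<3/2$ is shown to be either strongly rational or isomorphic to the Virasoro vertex operator algebra $L(c,0)$. The bound $3/2$ is sharp. This determines all simple unitary vertex operator algebras of central charge less than $3/2$ which are not rational, and likewise all conformal nets in this range which are not completely rational.

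2020MSC: 17B69, 81T05
\end{abstract}

\section{Introduction}

Vertex operator algebras have been classified one range of central charges at a time. A rational and $C_2$-cofinite algebra with $c=\tilde c<1$ is an extension of a Virasoro minimal model \cite{DZ}, and the conformal nets with $c<1$ are listed in \cite{KL}. At $c=1$, Dong and Jiang recognized the orbifolds $V_{{\mathbb Z}\alpha}^+$ from the dimensions of their subspaces of small weight \cite{DJ1}, \cite{DJ2}, and the strongly rational case has now been completed in \cite{GR}, \cite{X2}. Unitary theories with $c=1$ which need not be rational are treated in \cite{C2}, \cite{X1}, \cite{CGG}, under a condition on the Virasoro modules that occur.

All of this work relies on degenerate representations of the Virasoro algebra. For $c>1$ every unitary irreducible module other than the vacuum is a Verma module, and much less is known. Carpi \cite{C2} showed, for $c$ in a set containing $[2,25]$, that the Virasoro net has no proper extension built from sectors of finite dimension. We know of no earlier classification theorem for an interval of central charges above $1$ that allows arbitrary extensions.

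This paper gives such a theorem. We prove that a simple unitary vertex operator algebra with $c<3/2$ is strongly rational unless it is one of
$$L(c,0)\quad(1\le c<3/2),\qquad M(1)^+,\qquad M(1).$$
Nothing is assumed about generators, growth or modules. Thus for $1<c<3/2$ a single primary vector of positive weight, however large that weight may be, forces rationality. If $c$ is irrational and less than $3/2$, then $L(c,0)$ is the only simple unitary vertex operator algebra of central charge $c$, and the Virasoro net has no proper local extension.

The proof has three steps. Suppose that $V$ is not $C_2$-cofinite. First we take vectors of large weight orthogonal to $C_2(V)$ and magnify them near a point of the circle. In the limit they give a ground state of the net of $V$ on the real line with positive energy density. Second, modular theory provides this ground state with a dilation symmetry which does not come from $V$. Under it the energy-momentum tensor splits as
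$$T=\tfrac12(J+\lambda)^2+\kappa\,\partial J+T',$$
where $J$ is a current and $T'$ is a unitary Virasoro field commuting with $J$. Third, if $c<3/2$, then $T'$ has central charge less than $1/2$ and so vanishes. Every primary vector of $V$ then gives a primary vector in a Feigin--Fuchs module, and for $c>1$ this module has none of positive weight.

Several ingredients are borrowed. Large weight spaces of $V/C_2(V)$ are used to produce functionals in \cite{DRXZ}. The dilations come from the work of Borchers and Wiesbrock \cite{Bo}, \cite{W}. The free field formula for $T$ was used on the line in \cite{BS}, and Tanimoto \cite{T} built ground states of Virasoro nets from it; here we go from the ground state to the formula. The computation of commutators from scaling dimensions follows L\"uscher and Mack \cite{LM}. We also depend on the recent theorems recalled in Section 2.

The number $3/2$ cannot be increased, because $L(\frac12,0)\otimes L(c-\frac12,0)$ is unitary and not rational for every $c\ge3/2$. Unitarity cannot be dropped, as $L(-\frac{22}5,0)\otimes L(c+\frac{22}5,0)$ shows. The rational alternative does occur, for example at $c=8/7$, $81/70$ and $6/5$, and we do not classify the strongly rational algebras with $1<c<3/2$.

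Section 2 collects the facts we need about the Virasoro algebra and conformal nets. The ground state is constructed in Section 3 and the current in Section 4. Section 5 contains the main theorem and its consequences.

\section{Preliminaries}

Let $V(c,h)$ be the Verma module for the Virasoro algebra and $L(c,h)$ its irreducible quotient. The following facts are in \cite{FQS}, \cite{KR}.

\begin{prop}\label{vir}
(1) If the invariant Hermitian form on $L(c,0)$ is positive, then $c=0$ or $c\ge1/2$.

(2) Let $c>1$. Then $V(c,h)$ is irreducible for $h>0$, and the composition factors of $V(c,0)$ are $L(c,0)$ and $L(c,1)$.
\end{prop}

Let $M(1)$ be the Heisenberg vertex operator algebra generated by a vector $\beta$ of weight one and norm one, and let $M(1)^+$ be its even part. For $a\in\C$ the vector
$$\omega_a=\tfrac12\beta(-1)^2\1+a\beta(-2)\1$$
is a conformal vector of central charge $1-12a^2$. It defines the usual grading.

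\begin{lem}\label{fock}
If $1-12a^2>1$, then $M(1)$ has no nonzero vector of positive weight which is primary for $\omega_a$.
\end{lem}
\pf As a Virasoro module, $M(1)$ has the character of $V(c,0)$, where $c=1-12a^2$. So its composition factors are $L(c,0)$ and $L(c,1)$, and a primary vector of positive weight has weight one. But $L(1)\beta=-2a\1\neq0$. \qed

\medskip
From now on $V$ is a simple unitary vertex operator algebra of central charge $c$, with Hilbert space completion $\cH$ and vacuum $\Om$. Such an algebra is self-dual and of CFT type. It is called strongly rational if it is rational and $C_2$-cofinite. We refer to \cite{CKLW} for strong locality and conformal nets.

\begin{theorem}\label{known}
(1) {\rm\cite[Theorem 1]{DRXZ}} $V$ is rational if and only if it is $C_2$-cofinite.

(2) {\rm\cite[Theorem 1.1]{SL}} $V$ is strongly local. In particular its smeared fields satisfy polynomial energy bounds and generate a conformal net $\A$ on $\cH$.

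(3) {\rm\cite{HT1}, \cite{HT3}} Every conformal net arises in this way. By {\rm\cite{CKLW}} the net determines $V$.
\end{theorem}

Let $\D$ be the unit disc and $\HH$ the upper half-plane. Fix a M\"obius map $\psi:\D\to\HH$ with $\psi(0)=i$, and use it to identify the circle with $\R\cup\{\infty\}$. A real vector field $f\partial_x$ gives a self-adjoint operator $T(f)$. The group $e^{itT(f)}$ implements the flow of $f\partial_x$, and it lies in $\A(I)$ if $f$ is supported in $I$. Thus $T(1)$ generates the translations $\alpha_t$, and $T(1+x^2)=2L(0)$. For $f,g\in C_c^\infty(\R)$,
\begin{equation}\label{comm}
i[T(f),T(g)]=T(f'g-fg')-\frac{c}{24\pi}\int f'''g .
\end{equation}
Put $q(g)=\frac{c}{12\pi}\int((\sqrt g)')^2$. Let $\gamma$ be a compactly supported diffeomorphism of $\R$, implemented by $U(\gamma)$. Let $\xi=\gamma_*1$, and let $\chi\in C_c^\infty(\R)$ equal $1$ near the support of $\gamma$. By \cite{FH},
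\begin{equation}\label{qei}
U(\gamma)T(\chi)U(\gamma)^*=T(\chi+\xi-1)+q(\xi),\qquad T(g)\ge-q(g)\quad(0\le g\in C_c^\infty).
\end{equation}
The net $\A$ has the Reeh--Schlieder and Bisognano--Wichmann properties, and it is split \cite{MTW}.

Next we fix notation for fields in local coordinates. Let $\varphi$ be a germ of a univalent map from $(\C,0)$ to the sphere. For $u\in V$, write $u[\varphi]$ for the field of $u$ inserted at $\varphi(0)$ in the coordinate $\varphi$. We write $u(z)$ when $\varphi(\zeta)=z+\zeta$. If $k$ is a germ fixing $0$, then by \cite{H}
\begin{equation}\label{coord}
u[\varphi\circ k]=(R(k)u)[\varphi],\qquad R(k)=\exp\Big(\sum_{j\ge1}a_jL(j)\Big)k'(0)^{L(0)} .
\end{equation}
Here $a_j$ is a regular function of the $(j+1)$-jet of $k$ which vanishes at the identity. Correlation functions $\langle u_1[\varphi_1]\cdots u_r[\varphi_r]\rangle$ are M\"obius invariant. If the points $\varphi_j(0)$ are distinct and lie in $\HH$, then $u_1[\varphi_1]\cdots u_r[\varphi_r]\Om$ is a vector of $\cH$. It depends holomorphically on the insertions, its boundary values are the smeared fields applied to $\Om$, and $u[\psi]\Om=u$.

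The quasi-primary vectors are spanned by those $u$ for which $u(f)=\int f(x)u(x)dx$ is symmetric for all real $f$. We call these Hermitian.

The following is the boundedness of the pair-of-pants operator of Henriques and Tener \cite[Theorem A and Appendix A]{HT2}, which builds on \cite{HT1}.

\begin{theorem}\label{pants}
Let $\varphi_1,\varphi_2$ be univalent near $\overline\D$, and suppose they map $\overline\D$ onto disjoint subsets of the closure of $\HH$ in the sphere. There is a constant $C$ such that
$$\|u_1[\varphi_1]u_2[\varphi_2]\Om\|\le C\|u_1\|\,\|u_2\|\qquad(u_1,u_2\in V).$$
\end{theorem}

We shall use this when one of the discs touches the boundary at a single point. M\"obius maps of $\D$ into itself act on $\cH$ by contractions. So the same $C$ works after composing each $\varphi_j$ on the right with such a map.

Finally let $\U$ be the net of $M(1)$, acting on the Fock space $\F$. It is generated by the Weyl operators $e^{iJ(f)}$, where $i[J(f),J(g)]=\int f'g$. It is split. We need one consequence of the duality theorem for free fields \cite{Ar}, \cite{BS}.

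\begin{prop}\label{dual}
Let $I_1,I_2$ be bounded intervals with $\overline{I_1}\subset I_2$, and let $\chi\in C_c^\infty(I_2)$ equal $1$ on $I_1$. Then $\U(I_1)'\cap\U(I_2)$ is generated by the algebras of the two components of $I_2\setminus\overline{I_1}$ and the operators $e^{itJ(\chi)}$.
\end{prop}

\section{Existence of a ground state}

In the rest of the paper, until the main theorem, we assume that $V$ is not $C_2$-cofinite. Let $P=\bigoplus_hP_h$ be the orthogonal complement of $C_2(V)$ in $V$. Then $P_h\ne0$ for infinitely many $h$.

\begin{lem}\label{P}
(1) If $v\in P_h$ and $x\in V_n$, then every coefficient of $Y(x,z)v$ has weight at least $h-n$. In particular $L(j)P=0$ for $j\ge3$.

(2) $P$ is stable under $L(j)$ for $j\ge0$.
\end{lem}
\pf Let $x$ be quasi-primary of weight $n$. A mode of $x$ which lowers weights by more than $n$ is adjoint to a mode $y_{-k}$ with $k\ge2$. The latter maps $V$ into $C_2(V)$, so the former kills $P$. A general $x$ is a sum of derivatives of quasi-primary vectors of weight at most $n$. This proves (1). Part (2) holds because $C_2(V)$ is stable under $L(-j)$. \qed

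\medskip
We expand a bounded local operator in pointlike fields.

\begin{lem}\label{expand}
Let $X\in\A((-1,1))$. There are $x_n\in V_n$ with $\sum_n\|x_n\|^2\le\|X\Om\|\,\|X^*\Om\|$ such that
$$\langle u'(w')\,X\,u(w)\rangle=\sum_{n\ge0}\langle u'(w')\,x_n(0)\,u(w)\rangle$$
whenever $u,u'\in V$, ${\rm Im}\,w'<0<{\rm Im}\,w$ and $|w|,|w'|>1$.
\end{lem}
\pf Let $\Delta$ be the modular operator of $\A((-1,1))$ and $\Om$. Let $\varrho$ be the M\"obius rotation through a right angle about $\pm1$ which maps $\HH$ onto $\D$. We have $\|\Delta^{1/4}X\Om\|^2\le\|X\Om\|\,\|X^*\Om\|$. The map $\varrho\psi$ is a rotation of $\D$. Define $x_n$ by $x_n(0)=y_n[\varrho\psi]$, where $y_n$ is the component of $\Delta^{1/4}X\Om$ in $V_n$. Then $\|x_n\|=\|y_n\|$.

For distinct $w,w'$ outside $\overline\D$, the series in the statement is the pairing of $\sum x_n$ with a holomorphic family of vectors. So it converges to a holomorphic function $G(w',w)$.

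Suppose both points lie in the lower half-plane. Then $\langle u'(w')u(w)X\rangle=(\eta,X\Om)$, where $\eta$ is a vector with two insertions in $\HH\setminus\overline\D$. By the Bisognano--Wichmann property, $\eta\in\Dom\Delta^{-1/4}$, and $\Delta^{-1/4}$ moves the insertions by the corresponding rotation. Writing $(\eta,X\Om)=(\Delta^{-1/4}\eta,\Delta^{1/4}X\Om)$ gives $\langle u'(w')u(w)X\rangle=G(w',w)$.

Now take boundary values at distinct real points outside $[-1,1]$. By strong locality $u(w)$ commutes with $X$ there. So $G$ and $\langle u'(w')Xu(w)\rangle$ have the same boundary values on an open set, and they coincide. \qed

\medskip
For $L>1$ put $K_L=T(1+x^2/L^2)$. For $v\in V_h$ put $v_L=v[L\psi]\Om$. This is a dilate of $v$, and $K_Lv_L=(2h/L)v_L$. The flow $\rho_t^L$ of $(1+x^2/L^2)\partial_x$ consists of M\"obius maps, also for complex $t$. It tends to translation by $t$ as $L\to\infty$.

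\begin{lem}\label{est}
For each $r>0$ there is a constant $C$ with the following property. Let $L$ be large, $h\le rL^2$, $v\in P_h$ a unit vector and $X\in\A((-1,1))$. Let $E_m$ be the spectral projection of $K_L$ for $[0,2(h-m)/L]$, where $m\ge0$. Then
$$|(v_L,Xv_L)|\le C(\|X\Om\|+\|X^*\Om\|),\qquad\|E_mXv_L\|\le C\,2^{-m}\|X\| .$$
\end{lem}
\pf Put $F(\zeta)=\zeta-200/(\zeta+20i)$. On $\overline\HH$ we have $|\zeta+20i|\ge20$. It follows that $F$ is univalent there and maps $\HH$ into itself. Its image misses the disc $|w|\le6$. Indeed, $|F(\zeta)|\le6$ gives $|{\rm Re}\,\zeta|\le12$ and ${\rm Im}\,\zeta\le6$, and then ${\rm Im}\,F(\zeta)>6$. So Theorem \ref{pants} applies to $\varphi_1(z)=3i+\frac52z$ and $\varphi_2=F\psi$.

We first rewrite $v_L$ in terms of $\varphi_2$. Near $\zeta=i$ we have $L^{-1}F(L\zeta)=\zeta+O(L^{-2})$. Hence $L\psi=\varphi_2\circ\mu\circ k$, where $\mu$ is an automorphism of $\D$, and $k={\rm id}+O(L^{-2})$ is a germ fixing $0$. By (\ref{coord}), $v[L\psi]=u[\varphi_2\mu]$ with $u=R(k)v$. By Lemma \ref{P}, only $L(0),L(1),L(2)$ contribute to $u$. These operators have norm $O(h+1)$ on vectors of weight at most $h$. Therefore $\|u\|\le\exp O((h+1)/L^2)$, which is bounded.

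Put $\rho=\rho^L_{3i}$. For large $L$, the map $z\mapsto\rho(2z)$ sends $\D$ into $\varphi_1(\D)$. So Theorem \ref{pants} gives
\begin{equation}\label{geo}
\|x[\rho]\,v_L\|\le C\,2^{-n}\|x\|\qquad(x\in V_n).
\end{equation}
With $x_n$ as in Lemma \ref{expand}, we claim that
\begin{equation}\label{sum}
e^{-3(K_L-2h/L)}Xv_L=\sum_{n\ge0}x_n[\rho]\,v_L .
\end{equation}
The series converges by (\ref{geo}). Pair both sides with $u'_L$, where $u'\in V_j$. By M\"obius invariance, moving $x_n$ by $\rho$ multiplies its matrix coefficient by $e^{-6(j-h)/L}$. So the claim reduces to Lemma \ref{expand}.

Pairing (\ref{sum}) with $v_L$ gives the first estimate. In the coordinate $L\psi$, the insertion $x_n[\rho]$ is the field of a vector of weight at most $n$. So $E_mx_n[\rho]v_L=0$ for $n<m$ by Lemma \ref{P}. Since $e^{-3(K_L-2h/L)}\ge1$ on the range of $E_m$, the second estimate follows. \qed

\medskip
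A representation of $\A$ on the line means a compatible family of normal representations of the algebras $\A(I)$, where $I$ runs over the bounded intervals. Fix a nonzero $g_*\in C_c^\infty(\R)$ with $g_*\ge0$.

\begin{theorem}\label{ground}
There is an irreducible representation $\pi$ of $\A$ on the line, on a separable Hilbert space $\cK$, with the following properties.

(1) The translations are implemented by $e^{itH}$, where $H\ge0$ and $\ker H=\C\Om_\pi$ for a unit vector $\Om_\pi$.

(2) $\Om_\pi\in\Dom\pi(T(g_*))$ and $(\Om_\pi,\pi(T(g_*))\Om_\pi)=\Theta\int g_*$ with $\Theta>0$.
\end{theorem}
\pf Choose unit vectors $v\in P_h$ with $h\to\infty$. Put $L=\sqrt h$, and let $\phi_h$ be the state of $v_L$. After a dilation, Lemma \ref{est} applies to each bounded interval. By its first estimate, a subsequence of the $\phi_h$ converges on every $\A(I)$ to a state $\phi$ obeying the same estimate. In particular $\phi$ is normal on $\A(I)$.

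Let $\alpha_t^L={\rm Ad}\,e^{itK_L}$. For local $X$ we have $\alpha_t^L(X)\to\alpha_t(X)$ in the strong$^*$ topology, inside a fixed local algebra. The first estimate is uniform in $h$. Hence $\phi$ is translation invariant, and
$$\phi(X^*\alpha_t(X))=\lim\,(Xv_L,e^{it(K_L-2h/L)}Xv_L).$$
By the second estimate, the spectral measures on the right give the interval $(-\infty,-\varepsilon]$ a mass tending to zero, for each $\varepsilon>0$. So translations have positive generator in the GNS representation of $\phi$.

The dilation taking $v_L$ to $v$ turns $T(g_*)$ into $\sum g_nL(n)$, where
$$g_0=\frac{2+o(1)}{\pi L^2}\int g_*,\qquad g_n=O\big(L^{-2}(1+|n|/L)^{-3}\big).$$
So the mean of $T(g_*)$ in $\phi_h$ tends to $\frac2\pi\int g_*$. Put $A=\sum_{n>0}g_nL(n)$. By Lemma \ref{P}, $\|Av\|=O(1)$. Moreover,
$$\|A^*v\|^2=\|Av\|^2+\sum_{n>0}|g_n|^2\Big(2nh+\frac c{12}(n^3-n)\Big)=O(1).$$
Thus the second moments of $T(g_*)$ are bounded. In the state $\phi$, therefore, $T(g_*)$ has finite second moment and positive mean.

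Decompose the GNS representation into irreducible ones. Since $\A$ is split, almost all components are locally normal \cite[Appendix C]{KLM}. By positivity of energy, the translation group lies in the von Neumann algebra generated by the representation. So it decomposes too, and almost every component has positive energy and an invariant vector. A set of components of positive measure satisfies (2). Take one of them.

In this component the ergodic means of a local operator are scalars, by locality and irreducibility. Hence $\ker H$ is one-dimensional. \qed

\section{Existence of a current}

We now work in the representation $\pi$. In this section we write $T(f)$ for $\pi(T(f))$ and $\Om$ for $\Om_\pi$. Put $\cD=\bigcap_n\Dom H^n$.

\begin{lem}\label{bound}
For real $f\in C_c^\infty(\R)$, the operator $T(f)$ is essentially self-adjoint on $\cD$ and preserves $\cD$. The map $f\mapsto T(f)(1+H)^{-1}$ is a tempered distribution with values in the bounded operators, and (\ref{comm}) holds on $\cD$.
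\end{lem}
\pf For $a\in\R$ and real $g\in C_c^\infty(\R)$, define a self-adjoint operator $H_{a+g}$ by
$$e^{itH_{a+g}}=e^{itT(a\chi+g)}e^{-itT(a\chi)}e^{itaH}.$$
Here $\chi\in C_c^\infty(\R)$ equals $1$ on an interval which is large compared with $t$ and the support of $g$. The product of the first two factors does not depend on $\chi$, and it is a local cocycle for the translations. So the formula defines a one-parameter group. We have $H_1=H$ and $H_g=T(g)$. Trotter's formula in the vacuum representation and local normality give
\begin{equation}\label{trot}
(e^{itH_\xi/n}e^{itH_\eta/n})^n\longrightarrow e^{itH_{\xi+\eta}} .
\end{equation}
If $H_\xi$ and $H_\eta$ are bounded below, this convergence extends to ${\rm Im}\,t>0$. Kato's theorem \cite{K} then shows that $H_{\xi+\eta}$ is their form sum.

{\bf Claim:} If $0\le g<1$ and $b=\int g/(1-g)$, then $H_{1-g}\ge-q(1-g)-b\Theta$.

Choose $R$ larger than the diameter of the support of $g_*$, such that $H$ has no nonzero eigenvalue in $\frac{2\pi}R{\mathbb Z}$. For large $N$ put
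$$g_N(x)=\varepsilon_N\sum_{j=N+1}^{2N}g_*(x-jR),$$
with $\varepsilon_N=O(1/N)$ determined by $\int g_N/(1+g_N)=b$. Then $\xi_N=1-g+g_N$ satisfies $\int(1/\xi_N-1)=0$. So $\xi_N=\gamma_*1$ for a compactly supported diffeomorphism $\gamma$. By (\ref{qei}) and $H\ge0$ we get $H_{\xi_N}\ge-q(\xi_N)$. Also $q(\xi_N)\to q(1-g)$.

For fixed $t$ and large $N$ we have $e^{itH_{\xi_N}}=u_Ne^{itH_{1-g}}$, where $u_N=e^{itH_{1+g_N}}e^{-itH}$. The mean ergodic theorem gives $T(g_N)\Om\to b\Theta\Om$. Telescoping the product in (\ref{trot}) gives
$$\|(u_N-e^{itb\Theta})\Om\|\le|t|\,\|(T(g_N)-b\Theta)\Om\|\longrightarrow0 .$$
Each local operator commutes with $u_N$ for large $N$. Hence $u_N\to e^{itb\Theta}$ strongly, and $H_{\xi_N}\to H_{1-g}+b\Theta$ in the strong resolvent sense. This proves the claim.

By the claim and (\ref{qei}), $H$ is the form sum of $H_{1-g}$ and $T(g)$. So, as forms,
$$-q(g)\le T(g)\le H+q(1-g)+b\Theta .$$
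These forms are additive in $g$ by (\ref{trot}). They therefore extend to forms $\tau(f)$, linear in $f$, with $\pm\tau(f)\le C\|f\|_{C^1}(1+H)$ for $f$ supported in any interval of length one. Translation covariance gives $i[H,\tau(f)]=-\tau(f')$. By Nelson's commutator theorem \cite[Theorem X.36$'$]{RS}, $\tau(f)$ is an $H$-bounded operator which is essentially self-adjoint on every core for $H$. Covariance also shows that it preserves $\cD$.

It remains to identify its closure with $T(f)$. Let $g\ge0$ with $q(g)<\infty$. Then $H_{\varepsilon+g}$ extends $\varepsilon H+\tau(g)$, and it tends to $T(g)$ in the strong resolvent sense as $\varepsilon\downarrow0$. So $T(g)=\overline{\tau(g)}$. Every $f$ is a difference of two such functions, and the general case follows from (\ref{trot}). Differentiating the covariance of $T$ under diffeomorphisms gives (\ref{comm}) on $\cD$. \qed

\medskip
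Let $M(a)$ be the von Neumann algebra generated by the $\pi(\A(I))$ with $I\subset(a,\infty)$. By positivity of energy and locality, $\Om$ is cyclic and separating for $M(a)$. Let $\Delta$ and $\mathsf j$ be the modular operator and conjugation of $M(0)$, and put $D(s)=\Delta^{-is/2\pi}$. Borchers' theorem \cite{Bo} says that
$$D(s)e^{itH}D(s)^*=e^{ie^stH},\qquad\mathsf j\,e^{itH}\mathsf j=e^{-itH}.$$
In particular $D(s)M(a)D(s)^*=M(e^sa)$. For $I=(a,b)$ put
$$\B(I)=M(a)\cap M(b)' .$$
These algebras commute for disjoint intervals, they contain $\pi(\A(I))$, and they are covariant under translations and under $D(s)$. Set
$$T_s(f)=e^{-s}D(s)\,T(f(e^s\,\cdot))\,D(s)^* .$$
Each $T_s$ satisfies the conclusions of Lemma \ref{bound}, and $T_s(f)$ is affiliated with $\B(I)$ if $f$ is supported in $I$. By Nelson's theorem and Trotter's formula, the same affiliation holds for the closure of any real linear combination of the $T_s(f)$.

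We use the following remark twice. Let $Z$ be a polynomial in operators $T_s(f)$ with all $f$ supported in $(a,\infty)$. Then
\begin{equation}\label{sep}
Z\Om=0\quad\Longrightarrow\quad Z=0\ \text{ on }\cD .
\end{equation}
Indeed $(Z^*\eta,Y\Om)=(\eta,YZ\Om)=0$ for $\eta\in\cD$ and $Y\in M(a)'$, and $M(a)'\Om$ is dense.

\begin{lem}\label{split}
There are symmetric fields $\Phi_1,\Phi_2$ on $\cD$ with vanishing vacuum expectation such that
$$T_s(f)=e^{-2s}\Theta\int f+e^{-s}\Phi_1(f)+\Phi_2(f)\qquad(s\in\R).$$
The field $\Phi_d$ has scaling dimension $d$ under $D(s)$.
\end{lem}
\pf By the Stone--von Neumann theorem we may identify $\Om^\perp$ with $L^2(\R_+,dk/k;\cN)$ for some Hilbert space $\cN$. Here $H$ is multiplication by $k$, $(D(s)\eta)(k)=\eta(e^sk)$, and $\mathsf j$ acts pointwise by a conjugation $\mathsf j_0$ of $\cN$. Put $\hat f(k)=\int f(x)e^{ikx}dx$. By translation covariance,
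$$T(f)\Om=\Theta\Big(\int f\Big)\Om+\hat f\,t$$
for a function $t:\R_+\to\cN$. The vacuum expectation of (\ref{comm}) gives
\begin{equation}\label{norm}
\|t(k)\|^2=\frac{\Theta}{\pi}k^2+\frac{c}{48\pi^2}k^4 .
\end{equation}
Extend $t$ to negative arguments by $t(-k)=\mathsf j_0t(k)$.

If $f$ is real and supported in $(0,\infty)$, then $T(f)$ is affiliated with $M(0)$. So $\Delta^{1/2}(\hat ft)=\mathsf j(\hat ft)$. This means that $\hat ft$ extends holomorphically to the upper half-plane, lies in the Hardy space of the strip $0<{\rm Im}\log k<\pi$, and has boundary value $\hat ft$ on both half-axes. If $f$ is supported in $(-\infty,0)$, then $T(f)$ is affiliated with $M(0)'$, and the same holds in the lower half-plane.

By (\ref{norm}) and approximation, we may take $\hat f(k)=(1\mp ik)^{-3}$ in the two cases. It follows that $t$ is holomorphic on $\C\setminus\{0\}$. The Hardy bounds and the mean value inequality show that it has at most polynomial growth at $0$ and $\infty$. So $t$ is a Laurent polynomial, and (\ref{norm}) forces $t(k)=kt_1+k^2t_2$. Consequently
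$$T_s(f)\Om=e^{-2s}\Theta\Big(\int f\Big)\Om+e^{-s}\hat f\,kt_1+\hat f\,k^2t_2 .$$
Define $\Phi_1$ and $\Phi_2$ by the identity in the statement for two values of $s$. By (\ref{sep}) the identity then holds for all $s$. The scaling dimensions follow from it. \qed

\begin{lem}\label{transl}
Let $I$ be a bounded interval, and let $\chi\in C_c^\infty(\R)$ equal $1$ near $\overline I$.

(1) $e^{itH}$ is a strong limit of scalar multiples of operators $e^{itT(f)}$.

(2) For small $t$, the automorphisms ${\rm Ad}\,e^{itT_s(\chi)}$ and ${\rm Ad}\,e^{itH}$ agree on $\B(I)$.

(3) $e^{it\Phi_1(\chi)}$ commutes with $\B(I)$, and $[\Phi_2(\chi),\Phi_1(g)]=[H,\Phi_1(g)]$ for $g$ supported in $I$.
\end{lem}
\pf Choose $\chi_n\in C_c^\infty(\R)$ equal to $1$ on $[-n,n]$ with $\int_0^\infty(k+k^3)|\hat\chi_n|^2dk\to0$. For instance, average many widely different dilates of one cutoff function. Put $S_n=T(\chi_n)-\Theta\int\chi_n$. By (\ref{norm}), $S_n\Om\to0$. For each local $X$ and large $n$, $e^{itS_n}$ implements $\alpha_t$ on $\pi(X)$. Hence $e^{itS_n}\pi(X)\Om\to e^{itH}\pi(X)\Om$, which proves (1).

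For small $t$ and large $n$, the unitary $e^{-itT(\chi)}e^{itS_n}$ implements a diffeomorphism equal to the identity near $\overline I$. It is therefore a product of unitaries localized to the left and to the right of $I$, and it commutes with $\B(I)$. Letting $n\to\infty$ gives (2) for $s=0$. The general case follows by conjugating with $D(s)$.

Up to an additive constant, $\Phi_1(\chi)$ is a multiple of $T_1(\chi)-T_0(\chi)$. So the first part of (3) follows from (2) and Trotter's formula. The second part follows by differentiating (2) in $t$. \qed

\medskip
Put $\lambda=\sqrt{2\Theta}$ and $J=\Phi_1/\lambda$. This is where $\Theta>0$ is needed.

\begin{theorem}\label{miura}
There are real numbers $\kappa$ and $c'$ with
$$c=1+24\pi\kappa^2+c',\qquad c'=0\ \text{ or }\ c'\ge1/2,$$
such that $J$ and $\Phi_2$ have the vacuum correlation functions of $J$ and $\frac12:\!J^2\!:+\,\kappa\,\partial J+T'$ in $M(1)\otimes L(c',0)$. Here $T'$ is the Virasoro field of the second factor.
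\end{theorem}
\pf Write (\ref{comm}) for $T_s$ and compare powers of $e^{-s}$. We find that $\Phi_2$ satisfies (\ref{comm}) and that $i[J(f),J(g)]=\int f'g$. With $C(f,g)=i[\Phi_2(f),J(g)]$ we also find
\begin{equation}\label{anti}
C(f,g)-C(g,f)=J(f'g-fg') .
\end{equation}
By locality, $C$ is a tempered distribution supported on the diagonal. So $C(f,g)=\sum_jO_j(f^{(j)}g)$, a finite sum, where $O_j$ is a translation covariant field of dimension $2-j$.

The component of $O_j(f)\Om$ in $\Om^\perp$ has the form $\hat f(k)k^{2-j}n_j$ with $n_j\in\cN$. For $j\ge2$, square integrability at $k=0$ forces $n_j=0$. By (\ref{sep}), $O_2$ is then a real constant $-\kappa$, and $O_j=0$ for $j>2$. Lemma \ref{transl}(3) gives $O_0(g)=-J(g')$, and then (\ref{anti}) gives $O_1=J$. Thus
$$i[\Phi_2(f),J(g)]=-J(fg')-\kappa\int f''g .$$

Define $c'=c-1-24\pi\kappa^2$. The two fields of $M(1)\otimes L(c',0)$ named in the statement have these same commutators. Their correlation functions also satisfy the spectrum condition and have the same homogeneity.

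Suppose that the two systems of correlation functions agree for fewer than $n$ points. The difference of two $n$-point functions is then unchanged by permuting the fields. By the spectrum condition its Fourier transform is supported at the origin, so it is a polynomial. It is homogeneous of negative degree, so it vanishes. By induction the two systems agree.

The correlation functions in $\cK$ are positive. Continue them to insertions in $\HH$ and take Laurent coefficients as all insertions approach $i$. The two fields generate $M(1)\otimes L(c',0)$, so the invariant Hermitian form of this algebra is positive semidefinite. Now apply Proposition \ref{vir}(1). \qed

\section{Characterization of $L(c,0)$}

We continue to assume that $V$ is not $C_2$-cofinite, and we now assume also that $c<3/2$. By Theorem \ref{miura},
$$c'=0,\qquad c=1+24\pi\kappa^2\ge1 .$$
So the closed subspace generated from $\Om_\pi$ by $J$ and $\Phi_2$ is the Fock space $\F$. On it,
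\begin{equation}\label{ff}
\pi(T)=\tfrac12:\!(J+\lambda)^2\!:+\,\kappa\,\partial J .
\end{equation}

\begin{lem}\label{inside}
We have $\cK=\F$, and $\pi(\A(I))\subset\U(I_2)$ whenever $\overline I\subset I_2$.
\end{lem}
\pf For a bounded interval $I$, let $N(I)\subset\B(I)$ be generated by the $e^{iJ(f)}$ and $\pi(e^{iT(f)})$ with $f$ supported in $I$. The subspace $\F$ reduces $H$. By Lemma \ref{bound} it also reduces the fields, and hence $N(I)$. Since $\Om_\pi$ is separating, restriction to $\F$ is injective on $N(I)$. By (\ref{ff}) its image is $\U(I)$. Thus $N$ is a locally normal copy of $\U$.

Choose $I_1$ with $\overline I\subset I_1$ and $\overline{I_1}\subset I_2$. By the split property there is a type I factor $\mathcal M$ with $N(I_1)\subset\mathcal M\subset N(I_2)$. Let $e_{ij}$ be matrix units of $\mathcal M$. For $Y\in\pi(\A(I))$ put
$$Y_{ij}=\sum_ke_{ki}Ye_{jk}\in\B(I_2)\cap\mathcal M' .$$

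Let $I_3\supset I_2$ be a bounded interval. By Proposition \ref{dual}, locality and Lemma \ref{transl}(3), $Y$ commutes with $N(I_1)'\cap N(I_3)$. So $Y$, and hence $Y_{ij}$, commutes with $\mathcal M'\cap N(I_3)$. This algebra and $\mathcal M$ together generate $N(I_3)$. Therefore $Y_{ij}$ commutes with every $N(I_3)$, and by Lemma \ref{transl}(1) it commutes with $e^{itH}$.

It follows that $Y_{ij}\Om_\pi\in\C\Om_\pi$, so $Y_{ij}$ is a scalar. Thus $Y=\sum Y_{ij}e_{ij}$ lies in $\mathcal M\subset N(I_2)$. Finally $\cK=\F$ because $\Om_\pi$ is cyclic for $\pi$. \qed

\medskip
The shift $J\mapsto J-\lambda$ is an automorphism of $\U$ on the line, and it is inner on each bounded interval. Let $\pi_0$ be $\pi$ followed by this shift. Then
$$\pi_0(T)=\tfrac12:\!J^2\!:+\,\kappa\,\partial J .$$
In the notation of Section 2, this is the energy-momentum tensor of $\omega_a$, where $a^2=-2\pi\kappa^2$.

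\begin{lem}\label{isom}
There is an isometry $W:\cH\to\F$ with $W\Om=\Om_\pi$ and $WX=\pi_0(X)W$ for all local $X$. It intertwines the translations and the dilations.
\end{lem}
\pf On a given bounded interval, translations and dilations are implemented by $T(f)$, where $f$ equals $1$ or $x$ on a larger interval. There $f'$ is constant, so $J(f')$ acts trivially. Hence $\pi_0$ is covariant for the translations and dilations of $\U$.

The state $X\mapsto(\Om_\pi,\pi_0(X)\Om_\pi)$ is therefore locally normal and dilation invariant. When $X$ is contracted to the origin, it converges weakly to $(\Om,X\Om)1$. So this state is the vacuum state of $\A$. Now put $WX\Om=\pi_0(X)\Om_\pi$. \qed

\begin{lem}\label{prim}
If $V$ has a nonzero primary vector of weight $n>0$, then $M(1)$ has a nonzero vector of weight $n$ which is primary for $\omega_a$.
\end{lem}
\pf Take a nonzero Hermitian primary vector $x\in V_n$, and put $\eta(z)=Wx(z)\Om$ for $z\in\HH$. Then $\eta(z)\ne0$, and $\eta(z)$ is orthogonal to $\Om_\pi$. Let $y\in M(1)$ be a Hermitian quasi-primary vector of weight $d>0$ for the standard conformal vector. Covariance under translations and dilations gives
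\begin{equation}\label{two}
(y(w)\Om_\pi,\eta(z))=k_y\,(z-\bar w)^{-n-d}
\end{equation}
for some constant $k_y$.

We show that $k_y=0$ if $d>n$. Let $f$ be real, supported in a bounded interval $I$, with $\int f\ne0$. Let $\overline I\subset I_2$. By Lemma \ref{inside}, $Wx(f)\Om$ is a limit of vectors $Y\Om_\pi$ with $Y\in\U(I_2)$ self-adjoint. Hence $(y(g)\Om_\pi,Wx(f)\Om)$ is real for every real test function $g$ on the circle supported outside $I_2$. The support of $g$ may contain $\infty$.

Taking $g$ supported away from $\infty$ shows that $k_y$ is real. Now use the coordinate $-1/w$ near $\infty$. Reality says that
$$k_y\,w^{2d}\int f(z)(z-w)^{-n-d}dz$$
has the same boundary value, as a distribution, from the two half-planes. So it has no pole at $\infty$. This forces $k_y=0$ when $d>n$.

The space $\Om_\pi^\perp$ is the orthogonal sum of the M\"obius representations generated by an orthonormal basis of such vectors $y$. By (\ref{two}), the component of $\eta(z)$ belonging to $y$ is a multiple of $\partial^{\,n-d}y(z)\Om_\pi$ if $d\le n$, and it is zero otherwise. Therefore $\eta(z)=y'(z)\Om_\pi$ for a nonzero $y'\in M(1)$ of weight $n$.

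Since $W$ intertwines $T(g)$ with $\pi_0(T(g))$, the functions
$$w\mapsto\omega_a(w)y'(z)\Om_\pi\qquad\text{and}\qquad w\mapsto W\omega(w)x(z)\Om$$
have the same boundary values on $\R$. Both are holomorphic in $\HH\setminus\{z\}$, so they are equal. The second has a pole of order at most two at $w=z$, because $x$ is primary. Hence so does the first, and $y'$ is primary for $\omega_a$. \qed

\medskip
We can now drop the standing assumptions and prove the main result.

\begin{theorem}\label{main}
Let $V$ be a simple unitary vertex operator algebra of central charge $c<3/2$. Then exactly one of the following holds.

(1) $V$ is strongly rational.

(2) $1\le c<3/2$ and $V\cong L(c,0)$.

(3) $c=1$ and $V$ is isomorphic to $M(1)^+$ or $M(1)$.
\end{theorem}
\pf The algebras in (2) and (3) have infinitely many irreducible modules, so they are not rational. If $V$ is $C_2$-cofinite, then (1) holds by Theorem \ref{known}. Suppose it is not. Then the preceding lemmas apply, and $c=1-12a^2\ge1$.

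Let $c>1$. By Lemmas \ref{prim} and \ref{fock}, $V$ has no nonzero primary vector of positive weight. By unitarity $V$ is completely reducible as a Virasoro module. Hence $V=L(c,0)$.

Let $c=1$. Then $\kappa=0$, and $\pi_0(T)$ is the energy-momentum tensor of $\U$. By Lemma \ref{inside} and continuity of the net, $\pi_0(\A(I))\subset\U(I)$. These subalgebras are covariant under compactly supported diffeomorphisms, so they extend to a conformal subnet of $\U$ on the circle. The isometry $W$ intertwines the modular groups of bounded intervals, and these generate the M\"obius group. So the subnet is isomorphic to $\A$. The nontrivial conformal subnets of $\U$ are the nets of $L(1,0)$, $M(1)^+$ and $M(1)$ \cite{C1}. Theorem \ref{known}(3) completes the proof. \qed

\medskip
A strongly rational vertex operator algebra has rational central charge \cite{DLM}. This gives a characterization in terms of the dimensions of weight spaces.

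\begin{cor}
Let $V$ be a simple unitary vertex operator algebra with $1<c<3/2$. If $\dim V_n>\dim L(c,0)_n$ for some $n$, then $V$ is strongly rational and $c\in{\mathbb Q}$. In particular, $V\cong L(c,0)$ if $c$ is irrational.
\end{cor}

The net of a unitary strongly rational vertex operator algebra is completely rational \cite{OA}. Together with Theorem \ref{known}(3), this gives the version for nets.

\begin{cor}
A conformal net with $c<3/2$ is completely rational unless it is a Virasoro net with $c\ge1$, the $U(1)$-current net, or the even part of the latter. If $1<c<3/2$ and $c$ is irrational, the Virasoro net is the only conformal net of central charge $c$.
\end{cor}

\end{document}
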